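# Energy-critical wave maps on (1+2)-dimensional curved spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that wave maps from a $(1+2)$-dimensional curved spacetime into a compact manifold are locally well-posed in the energy space, which is the critical space. The lifespan depends only on the scale at which the energy of the data concentrates. The metric need only be $C^{1,\sigma}$ for some $\sigma>0$. The theorem of Gavrus, Jao and Tataru requires $H^s$ data with $s>1$ and two derivatives of the metric.

## 1. Introduction

Fix a Lorentzian metric $g$ on $\mathbb R_t\times\mathbb R^2_x$ and a compact submanifold $M$ of a Euclidean space, with second fundamental form $\mathcal S$. An $M$-valued map $u$ is a wave map if
$$|g|^{-1/2}\partial_i\big(|g|^{1/2}g^{il}\partial_lu\big)=-g^{il}\mathcal S(u)(\partial_iu,\partial_lu),\tag{1.1}$$
where $i,l\in\{0,1,2\}$. Write $u[t]=(u,\partial_tu)(t)$. The scale-invariant space of data is
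$$\mathcal H^1=\{(u_0,u_1):\mathbb R^2\to TM:\ \nabla u_0,u_1\in L^2\},$$
with the topology of $L^2$ for $(\nabla u_0,u_1)$ and of $L^2_{loc}$ for $u_0$.

Gavrus, Jao and Tataru [3] proved local well-posedness for $\nabla u_0,u_1\in H^{s-1}$, $1<s\le2$, when $\partial^2g\in L^2L^\infty$. They left the case $s=1$ open. We settle it under the following assumptions:

- $g_{il}$ and $g^{il}$ are bounded, and the time slices are uniformly space-like.
- $g\in C^{1,\sigma}(\mathbb R^{1+2})$ for some $\sigma>0$. Without loss of generality $\sigma\le1/4$.

The metrics of [3] are included, since they are $C^{1,1/2}$ by Bernstein's inequality in time.

**Theorem 1.1.** *There are $\epsilon_0,c>0$, depending only on $M$ and the above bounds, with the following property. Suppose that $(u_0,u_1)\in\mathcal H^1$, $0<r\le1$, and*
$$\sup_x\int_{B(x,r)}|\nabla u_0|^2+|u_1|^2<\epsilon_0^2.\tag{1.2}$$
*Then (1.1) has a solution $u[\cdot]\in C([0,cr];\mathcal H^1)$ with these data, such that:*

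1. *If $g$ and the data are smooth, then $u$ is smooth.*
2. *If $g_n\to g$ in $C^1$ with the same bounds, and $u_n[0]\to u[0]$ in $\mathcal H^1$, then $u_n[\cdot]\to u[\cdot]$ in $C([0,cr];\mathcal H^1)$. In particular, $u$ is the unique limit of smooth solutions.*
3. *Regularity $H^s_{loc}\times H^{s-1}_{loc}$ is preserved for $1<s\le1+\sigma/2$.*

Every element of $\mathcal H^1$ satisfies (1.2) for some $r$. Thus a singularity can form only by concentration of energy. For a product metric $-dt^2+h$ the energy is conserved, so solutions of small energy are global. Since the proof is local, this also holds on $\mathbb R\times\Sigma$ when $\Sigma$ is a closed surface or the hyperbolic plane. We do not address unconditional uniqueness, Lipschitz metrics, or the large energy threshold.

Theorem 1.1 follows from a result for small smooth data. Let $\mathbf m$ be the Minkowski metric, and let $o\in M$.

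**Theorem 1.2.** *There are $\eta_0,\epsilon>0$ such that the following holds. Let $g-\mathbf m$, $u_0-o$ and $u_1$ be smooth and compactly supported, with*
$$\|g-\mathbf m\|_{C^{1,\sigma}}\le\eta_0,\qquad\|(u_0-o,u_1)\|_{H^1\times L^2}\le\epsilon.$$
*Then the solution is smooth for $0\le t\le1$, and*
$$\|(u-o)[t]\|_{H^s\times H^{s-1}}\lesssim\|(u-o)[0]\|_{H^s\times H^{s-1}},\qquad1\le s\le1+\sigma/2.\tag{1.3}$$
*If such metrics converge in $C^1$ and such data converge in $H^1\times L^2$, then the solutions converge in $C([0,1];H^1\times L^2)$.*

### 1.1. Previous works

On Minkowski space, the small data problem was solved by Tataru [13] in the critical Besov space. It was solved in the energy space by Tao [11], Krieger [6] and Tataru [14]. Candy and Herr [2] reproved the Besov result using $U^2$ and $V^2$ spaces. For large energies, see Sterbenz and Tataru [10].

On curved backgrounds, critical results were obtained in space dimension at least four by Lawrie [7] and by Lawrie, Oh and Shahshahani [8]. Geba treated subcritical data in dimensions three to five (see [3, §1.1]). To our knowledge, [3] is the best previous result in dimension two. Schippa and Tataru [9] recently proved bilinear $L^p$ estimates for rough metrics, with a loss of derivatives.

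### 1.2. Reduction of Theorem 1.1 to Theorem 1.2

Start with smooth $g$ and smooth data, and fix $x_0$. An affine map preserving the time slices moves $x_0$ to $0$ and arranges $g(0)=\mathbf m$. Rescale by a small multiple of $r$, and cut off $g-\mathbf m$ outside a large ball. The metric is then as in Theorem 1.2, and the energy in $B(0,10)$ is $O(\epsilon_0^2)$.

Choose a smooth $s(x)$ with $|\nabla s|\le1/2$, equal to $0$ for $|x|\le5$ and to $1/10$ for $|x|\ge6$. With $\varphi$ a standard mollifier, set
$$\bar u(x)=\int\varphi(x')u_0(x+s(x)x')\,dx'.$$
By Poincaré's inequality, $\bar u$ is within $O(\epsilon_0)$ of $M$ on $B(0,8)$. It is within $O(\epsilon_0)$ of a single point $o\in M$ for $6\le|x|\le8$.

Let $\Pi$ be the nearest point projection to $M$. Replace $u_0$ by $\Pi(o+\chi(\bar u-o))$, where $\chi$ cuts off between radii $7$ and $8$. Cut off $u_1$ between radii $4$ and $5$. For fixed $o$, these operations are continuous in $H^1\times L^2$ and preserve $H^s\times H^{s-1}$ bounds. Theorem 1.2 now applies, and the local solutions fit together by finite speed of propagation.

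A convergent sequence of smooth metrics and data therefore gives solutions converging locally in $C(H^1\times L^2)$. The energy inequality outside a cone upgrades this to convergence in $C\mathcal H^1$. Smooth data are dense, by mollification followed by projection, and (1.1) passes to the limit. This defines $u$ in general. A diagonal argument gives (2), and (1.3) gives (3).

### 1.3. Proof of Theorem 1.2

Divide (1.1) by $|g^{00}|$, keeping the letter $g$ for the new coefficients. The operator becomes $\Box=\operatorname{div}d$, where
$$\operatorname{div}a=g^{il}\partial_ia_l+\Gamma^la_l,\qquad g^{00}=-1,\qquad\|g-\mathbf m\|_{C^{1,\sigma}}+\|\Gamma\|_{C^\sigma}\lesssim\eta_0.\tag{1.4}$$
All estimates below use only (1.4). For one-forms $a,a'$ we write
$$a\cdot a'=g^{il}a_ia'_l,\qquad Q(u,v)=du\cdot dv,\qquad T_ah=2a\cdot dh+(\operatorname{div}a)h.$$

*A change of unknown.* Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $k\ge0$ put $f_{<k}=\chi(e^{-k}\langle\nabla\rangle)f$ and $f_k=\partial_kf_{<k}$. Thus $f=\int_0^\infty f_k\,dk$.

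Let $\psi$ take values in $\mathbb R^{\dim M}$, and fix an orthonormal frame at $o$. For each $(t,x)$, let $k\mapsto y_k(t,x)$ be the horizontal curve in the orthonormal frame bundle that starts at this frame and has velocity components $\psi_k(t,x)$. The *development* $\mathcal D\psi$ is the base point of $y_\infty$.

Let $\phi^k$ and $A^k$ be the pullbacks by $y_k$ of the canonical form and the connection form. They vanish at $k=0$. With $R$ the curvature, the structure equations read
$$\partial_k\phi^k=d\psi_k+A^k\psi_k,\qquad\partial_kA^k=R(y_k)(\psi_k,\phi^k).\tag{1.5}$$
The tension field of the base point of $y_k$ is $\operatorname{div}\phi^k+A^k\cdot\phi^k$. Differentiate it using (1.5) and integrate over $k$. We find that $\mathcal D\psi$ is a wave map exactly when
$$\Box\psi=-\mathcal N(\psi),\qquad\mathcal N(\psi)=\int_0^\infty\mathcal N_k\,dk,\qquad\mathcal N_k=(T_{A^k}+V^k)\psi_k,\tag{1.6}$$
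where $V^kh=A^k\cdot A^kh+R(y_k)(h,\phi^k)\cdot\phi^k$.

Let $P_\lambda$, $\lambda\ge1$, be the dyadic spatial projections. Set
$$[\lambda:\kappa]=\min(\lambda/\kappa,\kappa/\lambda),\qquad\mathsf c_\lambda(\mathbf f)=\sum_\kappa[\lambda:\kappa]^{3\sigma/4}\|P_\kappa\mathbf f\|_{H^1\times L^2}.$$
A small exponent $0<\delta<\sigma/2$ will be fixed in Section 5. The following is proved in Appendix A.

**Proposition 1.3.** *Let $u$ be a smooth solution on $[0,T]\subset[0,1]$ with data as in Theorem 1.2. Then $u=\mathcal D\psi$ with $\psi\in C^2([0,T];B^3_{2,1})$ and*
$$\mathsf c_\lambda(\psi[t])\approx\mathsf c_\lambda((u-o)[t]).$$
*If $u_n[0]$ converges in $H^1\times L^2$, then $\psi_n[0]$ converges in $H^{1-\delta}\times H^{-\delta}$. If $\psi_n[t]$ converges in the latter space uniformly in $t$, then so does $u_n[t]$.*

*The estimates.* In Section 2 we construct spaces $S_\lambda$ for solutions at frequency $\lambda$, and $N_\lambda$ for sources. They satisfy
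$$\sup_t\|h[t]\|_{H^1\times L^2}+\lambda^{-\frac12}\|\Box h\|_{L^2}\lesssim\|h\|_{S_\lambda},\qquad\|F\|_{N_\lambda}\lesssim\|F\|_{L^1L^2}+\lambda^{-\frac12}\|F\|_{L^2}.\tag{1.7}$$
Two metrics with $\lambda\|g-g'\|_{L^\infty}\lesssim1$ give equivalent norms. Put
$$\|\psi\|_S^2=\sum_\lambda\|P_\lambda\psi\|_{S_\lambda}^2,\qquad\|\psi\|_*=\sup_\lambda\lambda^{-\delta}\|P_\lambda\psi\|_{S_\lambda}.$$
We use restriction norms on $[0,T]$. If $\|\psi\|_S,\|\psi'\|_S\le\epsilon_1\ll1$, the following hold.

*Linear estimate:*
$$\|h\|_{S_\lambda}\lesssim\|h[0]\|_{H^1\times L^2}+\|\Box h\|_{N_\lambda}.\tag{1.8}$$
*Nonlinear estimate:*
$$\|P_\lambda\mathcal N(\psi)\|_{N_\lambda}\lesssim\epsilon_1\sum_\kappa[\lambda:\kappa]^\sigma\|P_\kappa\psi\|_{S_\kappa}.\tag{1.9}$$
*Difference estimate:*
$$\|P_\lambda(\mathcal N(\psi)-\mathcal N(\psi'))\|_{N_\lambda}\lesssim\epsilon_1\lambda^\delta\|\psi-\psi'\|_*.\tag{1.10}$$
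*Commutator estimate:*
$$\|[\Box,P_\lambda]h(t)\|_{L^2}\lesssim\eta_0\sum_\kappa[\lambda:\kappa]^\sigma\|P_\kappa\partial_{t,x}h(t)\|_{L^2}.\tag{1.11}$$

*A priori bounds.* Let $u=\mathcal D\psi$ be smooth on $[0,T_1]$. Then
$$\Box P_\lambda\psi=\mathcal R_\lambda(\psi):=[\Box,P_\lambda]\psi-P_\lambda\mathcal N(\psi).$$
Take $\epsilon\ll\epsilon_1$. If $\|\psi\|_{S[0,T]}\le\epsilon_1$, then (1.8), (1.9) and (1.11) give
$$\|P_\lambda\psi\|_{S_\lambda[0,T]}\lesssim\mathsf c_\lambda(\psi[0]),\qquad\|\psi\|_{S[0,T]}\lesssim\epsilon.\tag{1.12}$$

To close the bootstrap, note that (1.7) and (1.8) give $\|P_\lambda\psi\|_{S_\lambda[0,T_1]}\le C_\psi\lambda^{-1}$. They also give the hypothesis for small $T$. Hence only finitely many $\lambda$ matter. For these, apply (1.7) and (1.8) to the difference between $P_\lambda\psi$ and an extension of its restriction to $[0,T]$. This yields
$$\|\psi\|_{S[0,T']}\lesssim\|\psi\|_{S[0,T]}+\epsilon$$
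whenever $T'-T$ is small, uniformly in $T<T'\le T_1$. So (1.12) holds with $T=T_1$, and Proposition 1.3 gives (1.3).

By [3, Theorem 1.1 and §1.2], for $s>1$ and our smooth metric, a smooth solution continues smoothly for a time depending only on the metric and on $\|(\nabla u,\partial_tu)(t)\|_{H^{s-1}}$. Thus (1.3) extends $u$ to $[0,1]$.

*Convergence.* Let $\psi,\psi'$ correspond to metrics $g,g'$, and suppose $\Lambda\|g-g'\|_{C^1}\le1$. Put $\tilde\psi=P_{\le\Lambda}\psi'$ and
$$\Delta=\sup_{\lambda\le\Lambda}\lambda^{-\delta}\|P_\lambda(\psi-\psi')\|_{S_\lambda}.$$
For $\lambda\le\Lambda$, (1.10) and (1.11) give
$$\|\mathcal R_\lambda(\psi)-\mathcal R_\lambda(\tilde\psi)\|_{N_\lambda}+\|\mathcal R'_\lambda(\psi')-\mathcal R'_\lambda(\tilde\psi)\|_{N_\lambda}\lesssim(\epsilon_1+\eta_0)\lambda^\delta(\Delta+\Lambda^{-\delta}).$$
Since $g^{00}=g'^{00}$, the terms $(\mathcal R_\lambda-\mathcal R'_\lambda)(\tilde\psi)$ and $(\Box-\Box')P_\lambda\psi'$ are $O(\Lambda\|g-g'\|_{C^1})$ in $L^\infty L^2$; see Step 1 of Section 6. Therefore
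$$\Delta\lesssim\|(\psi-\psi')[0]\|_{H^{1-\delta}\times H^{-\delta}}+\Lambda^{-\delta}+\Lambda\|g-g'\|_{C^1}.$$
By Proposition 1.3, convergent metrics and data give solutions converging in $C(H^{1-\delta}\times H^{-\delta})$. By (1.12), their high frequency tails are uniformly small in $H^1\times L^2$. This proves Theorem 1.2. ∎

### 1.4. Main ideas

*The development.* Equation (1.6) is semilinear and has no quadratic terms. Its gauge is modeled on Tao's caloric gauge [12] and on Tataru's continuous form [14] of the renormalization in [11]. Here we prescribe the velocity of the path, in its own frame, to be a linear Littlewood–Paley piece of the unknown.

*Transport of energy.* The averaged energy density of an angular piece of a wave is carried by nearly characteristic curves. Counting crossings of these curves gives bilinear estimates without a parametrix. Physical space arguments of this general kind go back to [5].

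*Divisibility.* As in [2], one factor in the bilinear estimates must be allowed to lie in $U^p$ with $p>2$. We obtain this by cutting time into $N$ intervals on which the bilinear norm is $O(N^{-\delta_0})$. This is a quantitative relative of the divisibility used in [10]. The proof uses a broad–narrow splitting in the spirit of [1].

*Multipliers.* The curvature coefficients multiply an interpolation space of the type used in [3]. The proof follows the idea of iterated paradifferential expansions from [14].

### 1.5. Notations and preliminaries

We write $z=(t,x)$, $\partial=\partial_{t,x}$, $\nabla=\nabla_x$ and $\|\cdot\|=\|\cdot\|_{L^2(\mathbb R^3)}$. Frequency means the spatial frequency $\langle\xi\rangle$. The constants in frequency localizations may be enlarged finitely many times. We use the identities
$$T_{df}h=\Box(fh)-f\Box h,\qquad T_{fa}h=fT_ah+(a\cdot df)h,\qquad2(a\cdot df)h=T_a(fh)-fT_ah.\tag{1.13}$$
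If $\Gamma^l=\partial_ig^{il}$, then $\Box$ is symmetric and $T_a$ is skew-symmetric for scalar-valued $a$.

To prove (1.11), note that the commutator contains no $\partial_t^2$. For $\kappa\approx\lambda$ use the standard Lipschitz commutator bound. Otherwise only the parts of $g$ and $\Gamma$ at frequency $\nu=\max(\lambda,\kappa)$ contribute, and these are $O(\eta_0\nu^{-1-\sigma})$ and $O(\eta_0\nu^{-\sigma})$.

## 2. Curved function spaces

### 2.1. The spaces $X^b$

Let $X$ be the Hilbert space with $\|h\|_X^2=\|h\|_{H^1(\mathbb R^3)}^2+\|\Box h\|^2$. Up to equivalence of norms it does not depend on $\Gamma$. There is a self-adjoint operator $\mathsf H\ge1$ on $L^2$ with $\|h\|_X=\|\mathsf Hh\|$. Set $\|h\|_{X^b}=\|\mathsf H^bh\|$ for $|b|\le1$.

Let $h_{(D)}$, $D\ge1$, be the dyadic spectral pieces of $h$, and put
$$K_D(h)=\inf_{h=h'+h''}\big(\|h'\|+D^{-1}\|h''\|_X\big).$$
For $0<b<1$,
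$$\|h\|_{X^b}^2\approx\sum_DD^{2b}\|h_{(D)}\|^2\approx\sum_DD^{2b}K_D(h)^2.$$
A *$D$-atom* is a function with $\|h\|\le1$ and $\|h\|_X\le D$.

By the Lipschitz commutator bound, smooth cutoffs to frequencies $\approx\lambda$ or $\lesssim\lambda$ are bounded on $X^b$. If $h_\lambda$ has frequency $\approx\lambda$, then so does $\Box h_\lambda$, up to an error $O(\lambda^{-\sigma}\|\partial h_\lambda\|)$ in $L^2$. Together with (1.11), this gives
$$\sum\|P_\lambda h\|_X^2\lesssim\|h\|_X^2,\qquad\Big\|\sum h_\lambda\Big\|_X^2\lesssim\sum\|h_\lambda\|_X^2.\tag{2.1}$$

Put $\|h\|_{E_\kappa}=\|(\kappa h,\partial h)\|_{L^\infty L^2}$, and let $J$ be a time interval. Suppose that $h$ has frequency $\approx\kappa$ and $\kappa^{-1}\le|J|\le1$, or that $h$ has frequency $\lesssim\kappa$ and $|J|=\kappa^{-1}$. Then
$$\|h\|_{E_\kappa(J)}\lesssim\kappa|J|^{-1/2}\|h\|_{L^2(J)}+|J|^{1/2}\|\Box h\|_{L^2(J)}.\tag{2.2}$$
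Indeed, integration by parts bounds $\|\partial_th\|^2$ on the middle third of $J$ by $\kappa^2\|h\|^2+\|h\|\|\Box h\|$ on $J$. The energy inequality then gives (2.2).

For an interval $I$, define $K_D^I(h)$ like $K_D(1_Ih)$, but with both parts supported in $\bar I$. Then $K_D^I(h)\le\|h\|_{L^2(I)}$. For disjoint intervals,
$$K_D\Big(\sum1_Ih_I\Big)^2\lesssim\sum K_D^I(h_I)^2.\tag{2.3}$$

**Lemma 2.1.** *For $\kappa\ge\sqrt D$ and $0<b<1/2$,*
$$K_D^I(h)\lesssim D^{-1}\|h\|_X+(\kappa D)^{-1/2}\|h\|_{E_\kappa},\tag{2.4}$$
$$K_D^I(h)\lesssim D^{-b}\|h\|_{X^b}+D^{-1/4}\|P_{\le\sqrt D}h\|_{L^\infty L^2}.\tag{2.5}$$

*Proof.* For (2.4), take $h''=\chi_Ih$, where $\chi_I$ is supported in $I$ and equals $1$ at distance $\kappa/D$ from its endpoints.

For (2.5), let $\|h\|_{X^b}=1$. The pieces $h_{(D')}$ with $D'>D$ sum to $O(D^{-b})$ in $L^2$. For $D'\le D$ and $\kappa>\sqrt D$, apply (2.4) to $P_\kappa h_{(D')}$, using (2.2) with $|J|=\min(1,\kappa/D')$. By (2.1), the sum over $\kappa$ contributes $(D'/D)^{1/2}\|h_{(D')}\|$. These contributions add up to $O(D^{-b})$.

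There remains $h''=P_{\le\kappa}\sum_{D'\le D}h_{(D')}$ with $\kappa=\sqrt D$. It satisfies $\|h''\|_X\lesssim D^{1-b}$. For $|J|=1/\kappa$ it also satisfies
$$\|h''\|_{L^2(J)}\lesssim D^{-b}+\kappa^{-1/2}\|P_{\le\kappa}h\|_{L^\infty L^2}.$$
Now (2.2) and (2.4) finish the proof. ∎

### 2.2. The spaces $S_\lambda$, $W_\lambda$ and $N_\lambda$

A *wave* of frequency $\lambda$ is an element of $X$ with frequency $\approx\lambda$. Let $U^p_\lambda$ be the atomic space generated by the step functions $\sum_I1_I(t)u_I[t]$, where the $I$ are disjoint intervals and the $u_I$ are waves with $\sum\|u_I\|_X^p\le1$.

For $v$ of frequency $\approx\lambda$, supported in $|t|\le3$, set
$$\|v\|_{S_\lambda}=\|v[\cdot]\|_{U^2_\lambda}+\lambda^{-1/2}\|v\|_X.$$
Let $p>2$ be close to $2$; it is chosen in Section 4. For $w$ of frequency $\lesssim\lambda$, set
$$\begin{aligned}\|w\|_{W_\lambda}={}&\|w\|_{E_\lambda}+\lambda^{-1/2}\|w\|_X+\sup_D(\lambda D)^{1/2}K_D(w)\\&+\inf_{w[\cdot]=\mathbf w+(r_0,r_1)}\big(\|\mathbf w\|_{U^p_\lambda}+\lambda^{1/2}\|(\lambda r_0,r_1)\|\big).\end{aligned}$$
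Finally, set
$$\|F\|_{N_\lambda}=\lambda^{-1/2}\|F\|+\lambda\sup_{\|w\|_{W_\lambda}\le1}|\langle F,w\rangle|.$$

The bounds (1.7) are immediate, and $S_\lambda\subset W_\lambda$ by (2.3) and (2.4). Changing $g$ to $g'$ multiplies the $X$ norm at frequencies $\lesssim\lambda$ by $O(1+\lambda\|g-g'\|_{L^\infty})$. The same is therefore true of all these norms.

Let $\Box_\lambda=\partial_ig^{il}_{\ll\lambda}\partial_l$, with coefficients truncated to frequencies $\ll\lambda$. Its flow is bounded on $H^1\times L^2$ and, by duality, on $L^2\times H^{-1}$. Let $\tilde P$ be a cutoff to frequency $\approx\lambda$ and $\chi(t)$ a cutoff on the unit scale. If $\Box_\lambda v=0$, commuting shows that $\chi\tilde Pv$ is a wave, with
$$\|\chi\tilde Pv\|_{E_\lambda}+\|\Box\chi\tilde Pv\|_{L^\infty L^2}\lesssim\min\big(\|v[t_0]\|_{H^1\times L^2},\lambda\|v[t_0]\|_{L^2\times H^{-1}}\big)\tag{2.6}$$
for $t_0\in\operatorname{supp}\chi$.

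**Lemma 2.2.** *Write a $D$-atom as $h=\sum_{\kappa\ge\sqrt D}h_\kappa$, where $h_\kappa=P_\kappa h$, except that the first term collects all frequencies $\le\sqrt D$. Put $a_\kappa=\|h_\kappa\|+D^{-1}\|h_\kappa\|_X$. Then*
$$\sum a_\kappa^2\lesssim1,\qquad\|h_\kappa\|_{W_\kappa}\lesssim(\kappa D)^{1/2}a_\kappa.$$

*Proof.* The first bound is (2.1). The first three parts of the $W_\kappa$ norm are controlled by (2.2) and by $K_{D'}(h_\kappa)\le a_\kappa\min(1,D/D')$.

Consider the last part. If $\kappa=\sqrt D$, put everything into $(r_0,r_1)$ and use (2.2). If $\kappa\ge D$, regard $h_\kappa$ as a single wave. Otherwise, split time into intervals $J$ of length $\kappa/D$. By Duhamel's formula and (2.6), the $U^2_\kappa$ norm of $1_Jh_\kappa[\cdot]$ is bounded by the right side of (2.2). These norms add in $\ell^2$ over disjoint intervals, which gives the claim. ∎

### 2.3. The linear estimate (1.8)

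We use three facts from [4, Section 2] about Hilbert space valued functions of time. Here $V^2$ is the space of right-continuous functions of bounded $2$-variation vanishing at $-\infty$.

- If $f$ is absolutely continuous with $f'\in L^1$ and $f(-\infty)=0$, then $\|f\|_{U^2}\lesssim\sup_{\|\mathbf z\|_{V^2}\le1}|\int\langle f',\mathbf z\rangle\,dt|$.
- $V^2\subset U^p$ for $p>2$.
- $V^2\subset\dot B^{1/2}_{2,\infty}$.

Since $\|(\Box-\Box_\lambda)h\|_{L^\infty L^2}\lesssim\eta_0\|h\|_{E_\lambda}$, it suffices to prove (1.8) for $\Box_\lambda$. Let $F$ extend $\Box_\lambda h$, and solve $\Box_\lambda v=\tilde PF$ with $v[0]=h[0]$. Then $\chi\tilde Pv$ extends $h$.

By (2.6) and the first fact, it is enough to show that $\lambda|\langle F,w\rangle|\lesssim\|F\|_{N_\lambda}$ for the following functions $w$. We have $w(t)=u_t(t)$, where $s\mapsto u_s$ is a family of waves, zero for $|s|>3$, which is bounded in $V^2$ for the norm on the left of (2.6).

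For $1\le\nu\le\lambda$, mollify this family in $s$ on the scale $1/\nu$, and restrict to $s=t$. Call the result $w^\nu$. By the third fact, the mollification error has $L^2_s$ norm $O(\nu^{-1/2})$, and the $n$th derivative in $s$ has norm $O(\nu^{n-1/2})$ for $n=1,2$. Hence
$$\lambda\|w-w^\nu\|+\|\partial_tw^\nu-(\partial_tu_s)|_{s=t}\|\lesssim\lambda^0\nu^{-1/2},\qquad\|w^\nu\|_X\lesssim\nu^{1/2}.$$
These bounds give $K_{\lambda\nu}(w^\lambda)\lesssim\lambda^{-1}\nu^{-1/2}$. By the second fact, $t\mapsto u_t[t]$ is bounded in $U^p_\lambda$. Thus $\|w^\lambda\|_{W_\lambda}\lesssim1$. Since $\|w-w^\lambda\|\lesssim\lambda^{-3/2}$, the claim follows. ∎

## 3. Bilinear estimates for waves

Put $m=\min(\lambda,\mu)$, $\Lambda=\max(\lambda,\mu)$ and
$$b_0=\frac14+\frac1{4(1+\sigma)}\in\Big(\frac38,\frac12\Big).$$

**Proposition 3.1.** *Let $u,v$ be waves of norm at most $1$, with frequencies $\lambda,\mu$.*

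*(i) For $b_0<b\le1$,*
$$\|uv\|_{X^b}\lesssim(\lambda\mu)^{b-1}m^{1/2},\qquad\|Q(u,v)\|\lesssim m^{1/2}.\tag{3.1}$$

*(ii) There is $\delta_0>0$ with the following property. Given $v$, $\lambda$ and $N\ge1$, one can divide $[-3,3]$ into $O(N)$ intervals so that, for every $u$ and every subinterval $I$ of one of them,*
$$\|Q(u,v)\|_{L^2(I)}+\lambda\mu K^I_{\lambda\mu}(uv)\lesssim N^{-\delta_0}\mu^{1/2}.\tag{3.2}$$

We may set $\Gamma=0$. Except in §3.3, we use only that $g$ is close to $\mathbf m$ and that $|\partial g|\le\eta\le1$. Bernstein's inequality gives
$$\lambda\mu\|uv\|+\|uv\|_X\lesssim m,\qquad\|2Q(u,v)-\Box(uv)\|\lesssim1.$$
It also bounds the left side of (3.2) by $O(m|I|^{1/2})$. So we may assume $m\gg1$.

Apply a smooth spacetime Fourier cutoff to $\frac12\le|\tau|/|\xi|\le2$. By ellipticity, the discarded parts of $u$ and $v$ are bounded in $H^2(\mathbb R^3)$. Their contribution $H$ to $uv$ therefore satisfies $\lambda\mu\|H\|+\|H\|_X\lesssim1$, which is negligible below. From now on $u$ and $v$ are localized in this way.

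### 3.1. Transport of energy

The *direction* of $\zeta=(\tau,\xi)$ is $-\operatorname{sgn}(\tau)\xi/|\xi|$. Let $\lambda^{-1/2}\le\beta\ll1$ and $\Xi=1+\eta/\beta$. Decompose $u=\sum u^\theta$ smoothly according to arcs $\theta$ of directions of length $\beta$.

Rotate so that $\theta$ is centered on the $x_1$ axis, and define
$$\Omega=\lambda^3\beta\big(1+|\lambda t|^2+|\lambda x_1|^2+|\beta\lambda x_2|^2\big)^{-10},$$
$$\rho^\theta=\Omega*|\partial u^\theta|^2,\qquad r^\theta=\lambda^{-1}\Omega*\big(|\Box u^\theta|+\Xi\lambda^{-1}|\partial^2u^\theta|\big).$$
Note that $\Omega*\Omega\lesssim\Omega$. Both $\rho^\theta$ and $r^\theta$ vary by bounded factors on boxes of size $\lambda^{-1}\times\lambda^{-1}\times(\beta\lambda)^{-1}$.

Let $\mathsf s$ be a multiplier whose symbol is bounded and smooth on the scale of the sector. Its kernel is dominated by $\Omega$, with any additional decay. Let $\Box_z$ denote $\Box$ with coefficients frozen at $z$. Since $|g(z)-g(z')|\le\eta|z-z'|$, at the point $z$ we have
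$$\lambda|\mathsf su^\theta|\lesssim\sqrt{\rho^\theta},\qquad|\mathsf s\Box_zu^\theta|\lesssim\lambda r^\theta.\tag{3.3}$$
The same bounds apply in each factor of a bilinear multiplier.

Let $\zeta_\theta(z)$ be the null covector with spatial part $(1,0)$ and negative time component. Its ray velocity $\mathsf v(z,\theta)$ is the spatial part of $g^{-1}\zeta_\theta$ divided by the time part. As $\theta$ varies, $\mathsf v(z,\theta)$ traces an ellipse close to the unit circle, with normal $\theta$. A *$\theta$-curve* is a curve $\gamma$ with $|\dot\gamma-\mathsf v(t,\gamma,\theta)|\le C\beta$.

**Lemma 3.2.** *The function $\sum_\theta\|\rho^\theta(t)\|_{L^1_x}$ is bounded in $L^1_t\cap L^\infty_t$, and $\sum\|r^\theta\|^2\lesssim(\Xi/\lambda)^2$. For each interval $J$ of length $1/\Xi$ there are positive measures $\mathfrak m_J^\theta$ on $\theta$-curves such that*
$$\rho^\theta(t)\,dx\le\int\delta_{\gamma(t)}\,d\mathfrak m^\theta_J(\gamma)\quad(t\in J),\qquad\sum_\theta|\mathfrak m_J^\theta|\lesssim1.$$
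*If the intervals $J$ partition $\mathbb R$, then $\sum_{J,\theta}|\mathfrak m_J^\theta|\lesssim\Xi$.*

*Proof.* On each half $\pm\tau>0$, the angular cutoffs are spatial multipliers. Together they form an $\ell^2$-valued symbol that is smooth on the scale $\beta\lambda$. This operator decays rapidly between squares of side $(\beta\lambda)^{-1}$, so its commutator with $g$ has norm $O(\eta/\beta\lambda)$. Consequently
$$\sum_\theta\|\partial u^\theta(t)\|_{L^2}^2\le e(t),\qquad\sum_\theta\|\Box u^\theta(t)\|_{L^2}^2\le n(t)+\Xi^2e(t),\tag{3.4}$$
with $e$ bounded in $L^1\cap L^\infty$ and $n$ bounded in $L^1$. Bounds of the same two forms hold for $\sqrt{\rho^\theta}$ and $\lambda r^\theta$. This proves the first sentence.

Drop the index $\theta$, and consider the energy current
$$\mathsf j^i=-\operatorname{Re}\big(g^{il}\partial_lu\,\partial_t\bar u\big)+\tfrac12\delta^i_0Q(u,\bar u).$$
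It satisfies $\mathsf j^0\approx|\partial u|^2$ and $|\partial_i\mathsf j^i|\lesssim|\partial u|(|\Box u|+|\partial u|)$.

On the sector, the symbol of $\Box_z$ is $\tau-a_z(\xi)$ times an elliptic factor of order one. So (3.3) gives
$$|\partial u-\zeta_\theta\partial_1u|\lesssim\beta\sqrt\rho+r.$$
The quadratic expression $(\mathsf j^1,\mathsf j^2)-\mathsf v\mathsf j^0$ vanishes when $\partial u$ is a multiple of $\zeta_\theta$. It therefore splits as $B_0+B_1$, with $|B_0|\lesssim\beta\rho$ and $|B_1|\lesssim r\sqrt\rho$.

The density $\tilde\rho=\Omega*\mathsf j^0\approx\rho$ solves
$$\partial_t\tilde\rho+\nabla\cdot(\mathsf v\tilde\rho+\Omega*B_0)=f,$$
$$f=\Omega*\partial_i\mathsf j^i-\nabla\cdot(\Omega*B_1)-\nabla\cdot\big(\Omega*(\mathsf v\mathsf j^0)-\mathsf v\tilde\rho\big).$$
Since $|\nabla\Omega|\lesssim\lambda\Omega$ and $|z||\nabla\Omega|\lesssim\beta^{-1}\Omega$,
$$|f|\lesssim\Omega*\big(\Xi\rho+\Xi^{-1}(|\Box u|^2+\lambda^2r^2)\big).$$

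The velocity field $\mathsf v+(\Omega*B_0)/\tilde\rho$ is Lipschitz, and its trajectories are $\theta$-curves. Solve the continuity equation along them, starting at a time in $J$ where the mass is at most its average. Replacing $f$ by $|f|$ gives a dominating measure of mass $O(\Xi\|\rho\|_{L^1(J)}+\|f\|_{L^1(J)})$. The required sums now follow from (3.4). ∎

**Lemma 3.3.** *Let $\theta$ and $\theta'$ be arcs of lengths $\beta\ge\beta'\ge\mu^{-1/2}$, at distance at least $\alpha\gg\beta$. Let $\rho^{\theta'}_v$ and $\mathfrak m=\mathfrak m^{\theta'}_J$ be associated with $v$. For $I\subset J$ and every $\theta$-curve $\gamma$,*
$$\int_I\rho_v^{\theta'}(t,\gamma(t))\,dt\lesssim\frac\mu\alpha\,\mathfrak m\Big\{\gamma':\min_I|\gamma'-\gamma|\le\frac2{\beta'\mu}\Big\}.\tag{3.5}$$
*If $\beta\ll\alpha^2$, the integral is also $O(\mu\beta'\alpha^{-2}|\mathfrak m|)$.*

*Proof.* Let $\mathsf B$ be the centered $\mu^{-1}\times(\beta'\mu)^{-1}$ rectangle with short side along $\theta'$. Since $\rho_v^{\theta'}$ is comparable to its averages over translates of $\mathsf B$, the integral is at most
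$$C\mu^2\beta'\int\big|\{t\in I:\gamma'(t)-\gamma(t)\in\mathsf B\}\big|\,d\mathfrak m(\gamma').$$
If this set is nonempty, the metric is constant up to $O(\beta')$ along both curves. Their relative velocity is then $\mathsf v(z_0,\theta')-\mathsf v(z_0,\theta)+O(\beta)$ for a fixed $z_0$. The main term has length $\gtrsim\alpha$, and its component along $\theta'$ is $\gtrsim\alpha^2$. The set therefore has measure $O(1/\beta'\mu\alpha)$, and measure $O(1/\mu\alpha^2)$ if $\beta\ll\alpha^2$. ∎

### 3.2. Lipschitz metrics

Let $H$ be obtained from $uv$ by a bilinear cutoff in the angle between the two directions. Suppose that the cutoff is supported in angles $\lesssim\bar\alpha$ and is smooth on a scale no smaller than the arcs used for $u$ and $v$. Then
$$\lambda\mu|H|+m|\partial H|\lesssim G,\qquad|\Box H|\lesssim\bar\alpha^2G+G',\tag{3.6}$$
where, summing over the pairs of arcs that meet the support of the cutoff,
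$$G=\sum\sqrt{\rho_u^\theta\rho_v^{\theta'}},\qquad G'=\frac1m\sum\Big(\lambda r_u^\theta\sqrt{\rho_v^{\theta'}}+\mu r_v^{\theta'}\sqrt{\rho_u^\theta}\Big).$$
To see the second bound, expand the symbol of $\Box_z$ at $\zeta+\zeta'$. In the cross term, replace $\tau,\tau'$ by $a_z(\xi),a_z(\xi')$. The result vanishes to second order when the directions agree, so it is $O(\lambda\mu\bar\alpha^2)$. What remains consists of the symbols of $\Box_z$ at $\zeta$ and $\zeta'$, with coefficients $O(\mu/m)$ and $O(\lambda/m)$. Now apply (3.3).

Decompose $uv=\sum H_\alpha$ according to dyadic angles
$$\alpha\ge\alpha_0=C\big(m^{-1/2}+(\eta/m)^{1/3}\big),$$
where $H_{\alpha_0}$ contains all smaller angles. For $H_\alpha$ use arcs of length a small multiple of $\alpha$. Then each arc has $O(1)$ partners, and $\Xi\lesssim m\alpha^2$.

Lemma 3.2 and the slow variation of the factor of lower frequency give
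$$\|G\|_{L^2\cap L^\infty L^2}\lesssim m\alpha^{1/2},\qquad\|G'\|\lesssim\Xi\alpha^{1/2}.$$
For $\alpha>\alpha_0$, apply (3.5) to the factor of lower frequency. Cauchy–Schwarz in $\theta$ gives
$$\|G\|^2\lesssim\frac m\alpha\sum_J\Big(\sum_\theta|\mathfrak m^\theta_{u,J}|\Big)\Big(\sum_\theta|\mathfrak m^\theta_{v,J}|\Big)\lesssim\frac{m\Xi}\alpha.$$
For $\alpha=\alpha_0$, this bound follows from the preceding one, since then $\Xi\approx m\alpha^2$. Therefore
$$\lambda\mu\|H_\alpha\|+\alpha^{-2}\|H_\alpha\|_X\lesssim m^{\frac12}\big(\alpha^{-\frac12}+\eta^{\frac12}\alpha^{-1}\big),\qquad\|H_\alpha\|_{E_\Lambda}\lesssim\alpha^{\frac12}.\tag{3.7}$$
Summation gives $\|uv\|_X\lesssim m^{1/2}$, and hence the bound for $Q$ in (3.1). It also gives, for all $\alpha>0$,
$$K_{\lambda\mu\alpha^2}(uv)\lesssim\frac{m^{1/2}}{\lambda\mu}\big(\alpha^{-1/2}+\eta^{1/2}\alpha^{-1}\big).\tag{3.8}$$

### 3.3. Proof of Proposition 3.1(i)

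It suffices to improve the last factor in (3.8) to $\alpha^{-2b_0}$ for $\alpha\le1$. For $\alpha\le1/m$ this follows from $\lambda\mu\|uv\|\lesssim m$. Otherwise put $\ell=\alpha^{1/(1+\sigma)}\ge1/m$, and take a partition $1=\sum\chi_q^2$ adapted to spacetime cubes $q$ of side $\ell$.

On each cube, make a quadratic change of coordinates that removes $\partial g$ at the center, and rescale to unit size. The new coefficients have derivatives $O(\ell^{1+\sigma})=O(\alpha)$. Normalize $g^{00}$ again, and extend the coefficients with the same bound.

In these coordinates, $\chi_qu$ has $X$ norm $O(a_q)$, where
$$a_q=\ell^{-1/2}\|(\lambda u,\partial u)\|_{L^2(q)}+\ell^{1/2}\|\Box u\|_{L^2(q)}.$$
Here $L^2(q)$ carries a rapidly decaying weight adapted to $q$. By nonstationary phase, the dyadic piece at frequency $\lambda'$ has norm $O([\lambda':\ell\lambda]^5a_q)$. The energy inequality gives $a_q\lesssim1$, and clearly $\sum a_q^2\lesssim\ell^{-1}$. Define $a_q'$ likewise for $v$.

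Apply (3.8) with $\eta\approx\alpha$ to these pieces and sum. Cut off the resulting decomposition near the cube, and undo the change of coordinates. This yields
$$K_{\lambda\mu\alpha^2}(\chi_q^2uv)\lesssim\ell^{3/2}\frac{(\ell m)^{1/2}}{\ell^2\lambda\mu}\alpha^{-1/2}a_qa_q'=\frac{m^{1/2}}{\lambda\mu}\alpha^{-1/2}a_qa'_q.$$
The decompositions have finitely overlapping supports, so they add in $\ell^2$. The resulting factor is $\alpha^{-1/2}\ell^{-1/2}=\alpha^{-2b_0}$. ∎

### 3.4. Proof of Proposition 3.1(ii)

Take $\eta=1$ and a small dyadic $\alpha$. It suffices to find $\alpha^{-O(1)}$ intervals on which the left side of (3.2) is $O(\alpha^{1/2}\mu^{1/2})$. In view of the bound $m|I|^{1/2}$, we may assume that $m$ exceeds any fixed power of $1/\alpha$.

The angles $\le\alpha$ are acceptable on every interval, by (3.7) and (2.4) with $\kappa=\Lambda$. For the sum of the other terms, use (3.6) with arcs of length $\beta_1=\alpha^3$ for $u$ and $\beta_2=\alpha^7$ for $v$. The term $\|G'\|\le\alpha^{-O(1)}$ is negligible. So we must arrange that $\|G\|^2_{L^2(I)}\lesssim\alpha^2\mu$.

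By Cauchy–Schwarz,
$$G^2\lesssim\beta_1^{-1}\sum_\theta\rho_u^\theta\Big(\sum_{\theta'}\rho_v^{\theta'}+\sum_{\operatorname{dist}(\theta',\theta'')\ge10\beta_2}\sqrt{\rho_v^{\theta'}\rho_v^{\theta''}}\Big),$$
where $\theta'$ and $\theta''$ are at distance $\gtrsim\alpha$ from $\theta$. Put $\beta_3=\alpha^{22}$, and first divide time into intervals $J$ of length $(1+1/\beta_3)^{-1}$. On each of them, the last assertion of Lemma 3.3 bounds the integral of the first term by
$$\beta_1^{-1}\mu\beta_2\alpha^{-2}=\alpha^2\mu.$$

For the second term, refine all arcs to length $\beta_3$. Each density is at most $\alpha^{-O(1)}$ times the sum of the nearby finer densities. Thus it suffices to arrange
$$\int_I\!\int\rho_u^{\theta_2}\sqrt{\rho_v^{\theta_1}\rho_v^{\theta_3}}\,dx\,dt\le\alpha^C\mu\tag{3.9}$$
for a prescribed $C$ and each triple of fine arcs at mutual distances $\gtrsim\beta_2$. We then take the common refinement of the partitions.

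Fix such a triple, and let $\mathfrak m_1,\mathfrak m_3$ be the two measures associated with $v$. Given a pair of curves $(\gamma_1,\gamma_3)$, let $z_0$ be the point of $\gamma_1$ at the start of $J$, and put $\mathsf v_n=\mathsf v(z_0,\theta_n)$. These three points lie on an ellipse, so they span a triangle of area $\gtrsim\beta_2^3$. Hence there is a vector $\mathbf n$ with
$$\mathbf n\cdot(\mathsf v_2-\mathsf v_1)=\mathbf n\cdot(\mathsf v_3-\mathsf v_2)=1,\qquad|\mathbf n|\lesssim\beta_2^{-3}\ll\beta_3^{-1}.$$
Let $t_*$ be the first point of $\bar J$ minimizing $|\mathbf n\cdot(\gamma_3-\gamma_1)|$. Let $\pi$ be the image of $\mathfrak m_1\otimes\mathfrak m_3$ under $t_*$. This measure has mass $O(1)$ and does not depend on $u$.

Suppose that $\gamma_1$ and $\gamma_3$ both come within $2/(\beta_3\mu)$ of a $\theta_2$-curve $\gamma$ during $I$. Then $\mathbf n\cdot(\gamma-\gamma_1)$ and $\mathbf n\cdot(\gamma_3-\gamma)$ have derivatives in $[\frac12,2]$ on $J$. Each of them is $O(\beta_3^{-2}\mu^{-1})$ at some time in $I$. Considering their sum, we see that $t_*$ lies in the $C\beta_3^{-2}\mu^{-1}$-neighborhood $I^+$ of $I$.

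By Cauchy–Schwarz along $\gamma$ and (3.5), it follows that
$$\int_I\sqrt{\rho_v^{\theta_1}\rho_v^{\theta_3}}(t,\gamma(t))\,dt\lesssim\mu\beta_2^{-1}\pi(I^+)^{1/2}.$$
Integrating over $\gamma$ gives the same bound for the left side of (3.9). That side is also trivially $O(\mu^2|I|)$.

For a large $C'$, divide $J$ at $O(\alpha^{-C'})$ points into open intervals of $\pi$-measure at most $\alpha^{C'}$. Remove the $C\beta_3^{-2}\mu^{-1}$-neighborhoods of these points and of the endpoints of $J$. The first bound gives (3.9) on the remaining intervals. Cut the removed neighborhoods into intervals of length $\alpha^{C'}/\mu$, on which the trivial bound gives (3.9). We have used $\alpha^{-O(1)}$ intervals. ∎

## 4. The product estimates

Fix $b_0<b_1<b_2<1/2$. From now on, $b\in(b_1,b_2)$.

**Proposition 4.1.** *If $p>2$ is close enough to $2$, then for all $\lambda,\mu$ and all $w,v$ in the unit balls of $W_\lambda,S_\mu$,*
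$$\|wv\|_{X^b}\lesssim\lambda^{b-1}\mu^{b-1/2},\qquad\|Q(w,v)\|\lesssim\mu^{1/2}.\tag{4.1}$$

*Proof.* Keep $m,\Lambda$ from Section 3. Put $x=D/\lambda\mu$ and $\mathsf K_D=\lambda\mu^{1/2}K_D$. For the first bound it suffices to show that $\mathsf K_D(wv)\lesssim x^{-b}$ for $b\in[b_1,b_2]$. We first take $D\le\Lambda^2$, so that $x\le\Lambda/m$.

We may replace $v[\cdot]$ by a $U^2_\mu$ atom $\sum1_Jv_J[\cdot]$. Suppose first that $w[\cdot]$ is replaced by a step function with at most $N$ steps, each of norm at most $N^{-1/2}$. Here $Q$ is computed on each step separately.

Bernstein's inequality and the frequency supports give
$$\|P_{\le\sqrt D}(u'v')\|_{L^\infty L^2}\lesssim\sqrt D\Lambda^{-2}$$
for unit waves $u',v'$. Hence (2.3), (2.5) and (3.1) yield
$$\mathsf K_D(wv)\lesssim x^{-b'}+(m/\Lambda)^{1/2}\lesssim x^{-b'}\qquad(b_0<b'<1/2).$$

Next, for each $J$, refine the steps of $w$ by the partition that Proposition 3.1(ii) associates with $v_J$. There are still $O(N)$ steps. Square summing (3.2) gives
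$$\|Q(w,v)\|\lesssim N^{-\delta_0}\mu^{1/2},\qquad\mathsf K_D(wv)\lesssim N^{-\delta_0}(1+x^{-1}).$$
Take a geometric mean of the two bounds for $\mathsf K_D$, with $b'<b_1$ if $x\le1$ and $b'>b_2$ if $x\ge1$. We obtain $\mathsf K_D(wv)\lesssim N^{-\delta_1}x^{-b}$ for a fixed $0<\delta_1\le\delta_0$.

Group the steps of a $U^p_\lambda$ atom according to their size $N^{-1/p}$, with $N$ dyadic. Each group contributes a factor $N^{1/2-1/p-\delta_1}$. We choose $p$ so that these factors are summable.

The remainder $(r_0,r_1)$ is estimated in $L^2$ by Bernstein's inequality. It contributes $(m/\Lambda)^{1/2}$ to $\mathsf K_D$ and $\lambda^{-1/2}m\le\mu^{1/2}$ to $\|Q\|$. This completes the case $D\le\Lambda^2$ and proves the bound for $Q$.

That bound gives $\|wv\|_X\lesssim\Lambda^{1/2}$. Hence $\mathsf K_D(wv)\lesssim x^{-1/2}$ for $D\ge\Lambda^2$. ∎

Let $\|f\|_{S_\mu}\le1$. Since $\|w\|_{L^\infty}\lesssim\|w\|_{W_\lambda}$, we have $\|T_{df}w\|\lesssim\mu^{1/2}\|w\|_{W_\lambda}$. By Lemma 2.2, every $D$-atom $h$ of frequency $\lesssim\Lambda$ satisfies
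$$\|T_{df}h\|\lesssim\mu^{1/2}\big((\Lambda D)^{1/2}+D^{3/4}\big).\tag{4.2}$$

**Lemma 4.2.** *Multiplication by $f$ is bounded on $X^b$, with norm $O(\|f\|_{S_\mu})$.*

*Proof.* By interpolation in $b$, it suffices to show $\|fh\|_{X^b}\lesssim D^b$ for $D$-atoms. By (4.1), a piece $h_\kappa$ from Lemma 2.2 contributes $D^b(D/\kappa\mu)^{1/2-b}$. This is summable over $\kappa\ge D/\mu$.

If other pieces are present, then $\mu<\sqrt D$. Apply (4.2) to their sum with $\Lambda=D/\mu$. Its product with $f$ is then a bounded multiple of a $D$-atom. ∎

**Lemma 4.3.** *Suppose that $\Gamma^l=\partial_ig^{il}$ and that $g$ has frequency $\lesssim\Lambda$. Let $\lambda\lesssim\Lambda$ and $\mu\le\nu\lesssim\Lambda$. For $w,f,f'$ in the unit balls of $W_\lambda,S_\mu,S_\nu$,*
$$\|T_{df}w\|_{X^{-b}}+\|Q(f,f')w\|_{X^{-b}}\lesssim\lambda^{b-1}\Lambda^{1-2b}\mu^{1/2-b}.\tag{4.3}$$

*Proof.* Put $T=T_{df}$ and $D_0=\Lambda\mu$. We need only test against functions of frequency $\lesssim\Lambda$, and we project their spectral pieces to the same range. Split such functions as $h=h_{lo}+h_{hi}$ at $D=D_0$. By symmetry and interpolation, $\Box$ maps $X^b$ to $X^{b-1}$. Also,
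$$\langle Th,h'\rangle=\langle fh,\Box h'\rangle-\langle h,\Box(fh')\rangle.\tag{4.4}$$

We first show that for $h,h'$ in the unit ball of $X^b$,
$$|\langle Th,h'\rangle|\lesssim D_0^{1-2b}.\tag{4.5}$$
For the pair $h_{lo},h'_{lo}$, use (4.4), Lemma 4.2 and $\|h_{lo}\|_{X^{1-b}}\lesssim D_0^{1-2b}$. For the other pairs of pieces, say at $D=xD_0\le D'=x'D_0$, let $T$ act on the lower one. By (4.2), their sum is at most
$$CD_0^{1-2b}\sum_{x\le x',\ x'>1}(x^{1/2}+x^{3/4})(xx')^{-b}.$$
This converges because $3/8<b<1/2$.

Now consider $\langle Tw,h\rangle$. The part $h_{hi}$ contributes $\mu^{1/2}D_0^{-b}$. For $h_{lo}$ use (4.4). By (4.1), the first term is $O(\lambda^{b-1}\mu^{b-1/2}D_0^{1-2b})$.

For the second term, $\|w_{(D)}\|\lesssim(\lambda D)^{-1/2}$, while (4.2) gives $\|\Box(fh_{lo})\|\lesssim D_0^{1-b}$. So this term is bounded by
$$\|w_{lo}\|_{X^{1-b}}\|fh_{lo}\|_{X^b}+\|w_{hi}\|\|\Box(fh_{lo})\|\lesssim\lambda^{-1/2}D_0^{1/2-b}.$$
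All three contributions are bounded by the right side of (4.3).

Finally, $2Q(f,f')w=T(f'w)-f'Tw$. Estimate the first term by (4.5) and (4.1), using $\nu\ge\mu$. Estimate the second by Lemma 4.2 and duality. ∎

## 5. The Moser estimate

Since $\mathcal N$ is local in time, it suffices to prove (1.9) and (1.10) for functions on $\mathbb R^3$. In this section and the next, $\|\psi\|_S\le\epsilon\ll1$. Fix $\delta=(\frac12-b_2)/4$, and set
$$c_k=\sum_\lambda[\lambda:e^k]^\delta\|P_\lambda\psi\|_{S_\lambda}.$$
Then $\|\psi_k\|_{S_{e^k}}\lesssim c_k$, $c_j\le e^{\delta|j-k|}c_k$, and $\int c_k^2\,dk\lesssim\epsilon^2$.

Write $\omega^k=(\phi^k,A^k)$. The symbol $F_k$ stands for $F(y_k)$, where $F$ is a smooth tensor-valued function on the frame bundle that may change at each occurrence. Schematically,
$$\partial_k\omega^k=(d\psi_k,0)+\psi_kF_k\omega^k,\qquad dF_k=F_k\omega^k,\qquad\partial_kF_k=\psi_kF_k.\tag{5.1}$$
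We repeatedly use the following form of Gronwall's inequality.

**(G)** *Let $Z$ be a Banach space on which $\psi_kF_k$ acts with norm $O(\epsilon)$, and let $\vartheta\ge2\delta$. Suppose $\partial_kq_k=f_k+\psi_kF_kq_k$, $q_0=0$, and $\|f_k\|_Z\le Bc_ke^{\vartheta k}$. Then $\|q_k\|_Z\lesssim Bc_ke^{\vartheta k}$.*

By (G) and induction on $n$,
$$\|\nabla^n\omega^k\|_{L^\infty L^q}\lesssim c_ke^{(n+1-2/q)k}\quad(4\le q\le\infty),\qquad\|\omega^k\|_{L^\infty L^2}\lesssim\epsilon.\tag{5.2}$$
For the last bound, integrate (5.1) and use $\|\psi_j\omega^j\|_{L^\infty L^2}\lesssim c_j^2$.

We also have
$$\|\omega^k\cdot dw\|\lesssim c_ke^{k/2}\|w\|_{W_\lambda},\qquad\|\omega^k\cdot\omega^k\|+\|\operatorname{div}\omega^k\|\lesssim c_ke^{k/2}.\tag{5.3}$$
To prove this, apply (G) in $L^2$ to the three quantities in turn. The source for the first is $Q(\psi_k,w)$, which is bounded by (4.1). The other sources consist of $\Box\psi_k$ and quantities already estimated. It follows that
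$$\|T_{dF_k}w\|\lesssim c_ke^{k/2}\|w\|_{W_\lambda}.\tag{5.4}$$

**Proposition 5.1.** *Multiplication by $F(y_k)$ is bounded on $X^b$, uniformly in $k$.*

*Proof.* Consider the following assertion, for every $F$, every $\Lambda\gtrsim e^k$, and every $D$-atom $h$ of frequency $\lesssim\Lambda$:
$$\|F_kh\|_{X^b}\lesssim_FD^b\Theta^q,\qquad\Theta=1+e^k\Lambda/D.\tag{5.5}$$
By (5.4) and Lemma 2.2, $\|F_kh\|_X\lesssim D\Theta^{1/2}$. So (5.5) holds with $q=1/4$. We will lower $q$ by a fixed amount, until it reaches $0$. Letting $\Lambda\to\infty$ and interpolating in $b$ then proves the proposition.

Decompose $h$ as in Lemma 2.2, and put $k(\kappa)=\min(k,\log_+(D/\kappa))$. By (5.1),
$$F_kh=\sum_\kappa F_{k(\kappa)}h_\kappa+\sum_\kappa\int_{k(\kappa)}^kF_j\psi_jh_\kappa\,dj.\tag{5.6}$$

The first sum is a bounded multiple of a $D$-atom. Indeed, $|\partial F_{k(\kappa)}|\lesssim D/\kappa$. So the part of $F_{k(\kappa)}$ at frequencies $\gtrsim\kappa$ is $O(D/\kappa^2)$, which is summable. Almost orthogonality therefore controls the sums of $F_{k(\kappa)}h_\kappa$, $F_{k(\kappa)}\partial h_\kappa$ and $F_{k(\kappa)}\Box h_\kappa$. The terms $(\partial F_{k(\kappa)})h_\kappa$ sum to $O(D)$. Finally, by (5.4),
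$$\sum_\kappa\|T_{dF_{k(\kappa)}}h_\kappa\|\lesssim D\sum_{\kappa<D}c_{k(\kappa)}a_\kappa\big(e^{k(\kappa)}\kappa/D\big)^{1/2}\lesssim D.$$
Here the terms with $k(\kappa)=k$ form a geometric series, and we use Cauchy–Schwarz for the others.

In the second sum, put $H=\psi_jh_\kappa$ and $Y=e^j\kappa/D\ge1$. Fix $b'\in(b,b_2)$. By (4.1),
$$\|H\|\lesssim c_ja_\kappa,\qquad\|H\|_{X^{b'}}\lesssim c_ja_\kappa D^{b'}Y^{b'-1/2}.$$
Interpolating, we find $\vartheta>0$, independent of $q$, such that
$$\sum_{D'}(D')^s\|H_{(D')}\|\lesssim c_ja_\kappa D^sY^{-4\vartheta}\qquad(b-\tfrac14\le s\le b).$$

Apply (5.5), with $j$ in place of $k$, to the pieces $H_{(D')}$ projected to frequencies $\lesssim\max(\kappa,e^j)$. This gives
$$\|F_jH\|_{X^b}\lesssim c_ja_\kappa D^bY^{-4\vartheta}\big(1+e^j\max(\kappa,e^j)/D\big)^q.$$
Since $\kappa^2\ge D$, the expression in parentheses is $O(\min(\Theta,Y^2))$. The bound is therefore
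$$O\big(c_ja_\kappa D^bY^{-2\vartheta}\Theta^{(q-\vartheta)_+}\big).$$
We can sum in $\kappa$ and integrate in $j$ by Young's inequality, since $a\in\ell^2$ and $c\in L^2$. This proves (5.5) with $(q-\vartheta)_+$ in place of $q$. ∎

## 6. The nonlinear estimates (1.9) and (1.10)

Fix $k$, and put $\kappa=e^k$. We regard $\mathcal N_k=(T_{A^k}+V^k)h$ as linear in $h=\psi_k$. For (1.9), it suffices to prove
$$\|P_\lambda\mathcal N_k\|_{N_\lambda}\lesssim\epsilon[\lambda:\kappa]^\sigma\qquad\text{when }\|h\|_{S_\kappa}=1.\tag{6.1}$$

**Step 1. (Truncating the metric.)** Replace $g$ by $g_{\ll\kappa}$ and $\Gamma^l$ by $\partial_ig^{il}_{\ll\kappa}$. The coefficient $g^{00}$ does not change, and the structure equations give $\partial_tA_l=\partial_lA_0+F\omega\omega$. So the error is a sum of products $qn$ of the following kind. The factor $q$ is $\kappa(g-g_{\ll\kappa})$ or the change in $\Gamma$. The factor $n$ is one of
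$$\kappa^{-1}A^k\partial h,\qquad\kappa^{-1}(\nabla A^k)h,\qquad\kappa^{-1}F_k\omega^k\omega^kh,\qquad A^kh.$$
We have $\|q\|_{L^\infty C^\sigma}\lesssim1$. By (5.2), the pair $(n,\kappa^{-1}\nabla n)$ is $O(\epsilon)$ in $L^\infty L^2$ and $O(\epsilon\kappa^{-1/2})$ in $L^\infty L^{4/3}$. Hence
$$\|P_\lambda(qn)\|_{L^\infty L^2}\lesssim\epsilon[\lambda:\kappa]^\sigma,$$
which is acceptable.

From now on, all operators and spaces refer to the truncated metric. The norms of $\psi_j$, $j\le k$, change by bounded factors. The $W_\lambda$ norm changes by at most $O(1+\lambda/\kappa)$.

**Step 2. (Multipliers.)** Let $\mathcal A$ be the algebra of functions $f$ such that $\kappa^{-n}\nabla^nf$, for $n\le3$, lies in $L^\infty\cap L^\infty\dot H^1$ and multiplies $X^b$. For $j\le k$,
$$\|\psi_j\|_{\mathcal A}\lesssim c_j,\qquad\|F_j\|_{\mathcal A}\lesssim1.\tag{6.2}$$
The first bound is Lemma 4.2. The second, for $n=0$, follows from Proposition 5.1 and (5.2). For $n\ge1$ argue by induction, using $dF_j=F_j\omega^j$ and applying (G) to the spatial components of $\omega^j$.

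**Step 3. (The $L^2$ bound.)** By (5.3), $\|\mathcal N_k\|\lesssim\epsilon\kappa^{1/2}$, which suffices if $\lambda\ge\kappa$.

For $\lambda<\kappa$, use $Z=L^2H^{-3/4}$. This space contains $L^2L^{8/7}$. The algebra $\mathcal A$ acts on it, since $L^\infty\cap\dot H^1$ multiplies $H^{3/4}(\mathbb R^2)$. Write
$$\mathcal N_k=\int_0^k\psi_jF_j\,\omega^j\cdot dh\,dj+(\operatorname{div}A^k+V^k)h.$$
If $e^j\ll\kappa$, then $Q(\psi_j,h)$ has frequency $\approx\kappa$. So (G) gives $\|\omega^j\cdot dh\|_Z\lesssim c_je^{j/2}\kappa^{-3/4}$.

In each remaining term, place the undifferentiated factor $\psi_j$ or $h$ in $L^\infty L^{8/3}$, where it gains $\kappa^{-3/4}$, and use (5.3). Thus $\|\mathcal N_k\|_Z\lesssim\epsilon\kappa^{-1/4}$, and
$$\lambda^{-1/2}\|P_\lambda\mathcal N_k\|\lesssim\epsilon(\lambda/\kappa)^{1/4}.$$

**Step 4. (The main bound.)** Let $w$ have frequency $\approx\lambda$ and $\|w\|_{W_\lambda}\le1$. Put
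$$\Lambda=\max(\lambda,\kappa),\qquad\vartheta=\tfrac12-b,\qquad\varrho=(\kappa/\Lambda)^3.$$
Let $Z^+$ have the norm $\sum_{n\le3}\kappa^{-n}\|\nabla^n\cdot\|_{X^{-b}}$. Let $Z^-$ be the dual of the space with norm $\sum_{n\le3}\kappa^{-n}\|\nabla^n\cdot\|_{X^b}$. The algebra $\mathcal A$ acts on both.

Let $(v,Z,B)$ be either of the triples
$$(h,\ Z^+,\ \kappa^{b-1}\Lambda^{1-2b}),\qquad(w,\ Z^-,\ \varrho\lambda^{b-1}\Lambda^{1-2b}).$$
For $j'\le j\le k$, Lemma 4.3 gives
$$\|T_{d\psi_j}v\|_Z\lesssim Bc_je^{\vartheta j},\qquad\|Q(\psi_{j'},\psi_j)v\|_Z\lesssim Bc_jc_{j'}e^{\vartheta j'}.$$
Here we used that these functions have frequency $\lesssim\kappa$ when $v=h$, and frequency $\approx\lambda$ when $v=w$ and $\lambda\gg\kappa$.

Apply (G) in turn to $(\omega^{j'}\cdot d\psi_j)v$ as a function of $j'$, then to $(\omega^j\cdot\omega^j)v$, and then to $T_{\omega^j}v$. By (5.1) and (1.13), the three sources are
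$$Q(\psi_{j'},\psi_j)v,\qquad(\omega^j\cdot d\psi_j)v,\qquad T_{d\psi_j}v+F_j(\omega^j\cdot d\psi_j)v+\psi_jF_j(\omega^j\cdot\omega^j)v.$$
Using (1.13) once more, we obtain
$$\|T_{F_j\omega^j}v\|_Z+\|F_j(\omega^j\cdot\omega^j)v\|_Z\lesssim Bc_je^{\vartheta j}.\tag{6.3}$$
On the other hand, (4.1) and frequency localization give
$$\|\psi_jw\|_{(Z^+)^*}\lesssim\varrho\lambda^{b-1}c_je^{-\vartheta j},\qquad\|\psi_jh\|_{(Z^-)^*}\lesssim\kappa^{b-1}c_je^{-\vartheta j}.\tag{6.4}$$

By (1.5), the derivative $\partial_jA^j$ has no term linear in $\psi$. With $a=F_j\omega^j$, we therefore have, schematically,
$$\partial_j(T_{A^j}+V^j)=T_{\psi_ja}+a\cdot d\psi_j+\psi_jF_j\,\omega^j\cdot\omega^j.$$
Apply this to $h$ and pair with $w$. By (1.13) and skew-symmetry, the result is a combination of
$$\langle T_ah,\psi_jw\rangle,\qquad\langle T_aw,\psi_jh\rangle,\qquad\langle F_j(\omega^j\cdot\omega^j)h,\psi_jw\rangle.$$
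In each of these, the exponentials in (6.3) and (6.4) cancel. Integrating in $j$ gives
$$\lambda|\langle\mathcal N_k,w\rangle|\lesssim\varrho\lambda^b\kappa^{b-1}\Lambda^{1-2b}\int_0^kc_j^2\,dj.$$
After including the factor $1+\lambda/\kappa$ from Step 1, this is $O(\epsilon^2[\lambda:\kappa]^b)$. We have proved (6.1), and hence (1.9).

**Step 5. (Differences.)** Consider the segment $\psi^s=\psi+s(\psi'-\psi)$ and, for fixed $k$, the derivation
$$\partial_*=\epsilon\kappa^{-\delta}\|\psi-\psi'\|_*^{-1}\partial_s.$$
For $j\le k$ we have $\|\partial_*\psi_j\|_{S_{e^j}}\lesssim\epsilon e^{\delta(j-k)}$.

The component $\omega^j(\partial_*)$ solves (5.1) with source $\partial_*\psi_j$. Since $\epsilon\ll\delta$, Gronwall's inequality shows that it is $O(\epsilon)$ in $\mathcal A$. So is $\partial_*F_j=F_j\omega^j(\partial_*)$.

Now replace each norm $\|f\|$ by $\|f\|+\|\partial_*f\|$, and replace $c_j$ by $c_j+\epsilon e^{-\delta|j-k|}$. We have just shown that (6.2) remains valid. The derivation $\partial_*$ commutes with $\partial$ and annihilates $g$, $\Gamma$ and $w$. By the Leibniz rule, the multilinear estimates of Section 4 remain valid too.

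Apart from (G), Hölder's inequality and Bernstein's inequality, these are the only inputs to (5.2), (5.3) and Steps 1, 3 and 4. We conclude that
$$\|P_\lambda\partial_*\mathcal N_k\|_{N_\lambda}\lesssim\epsilon[\lambda:\kappa]^\sigma\big(\|\psi_k\|_{S_\kappa}+\|\partial_*\psi_k\|_{S_\kappa}\big)\lesssim\epsilon^2[\lambda:\kappa]^\sigma.$$
Equivalently,
$$\|P_\lambda\partial_s\mathcal N_k\|_{N_\lambda}\lesssim\epsilon\kappa^\delta[\lambda:\kappa]^\sigma\|\psi-\psi'\|_*.$$
Since $\delta<\sigma$, integration in $k$ and $s$ proves (1.10). ∎

## Appendix A. The development map

We prove Proposition 1.3. All norms here are spatial. Let $\mathcal B=B^3_{2,1}(\mathbb R^2)$. This is a Banach algebra, and $\int\|\psi_k\|_{\mathcal B}\,dk\lesssim\|\psi\|_{\mathcal B}$. The equation for $y_k$ therefore defines a smooth map $\mathcal D$ from $\mathcal B$ to the manifold of $M$-valued maps in $o+\mathcal B$.

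Let $\mathbf e_k$ be the frame $y_k$, viewed as a linear isometry into the ambient space. Let $\omega^k[f]$ solve (5.1) with $f_k$ in place of $d\psi_k$. Then $\mathcal D\psi-o=\int\mathbf e_k\psi_k\,dk$, and the derivative of $\mathcal D$ is
$$L_\psi f=\int_0^\infty\big(\mathbf e_kf_k+F_k\omega^k[f]\psi_k\big)\,dk=\mathbf e_\infty\Big(f+\int_0^\infty A^k[f]\psi_k\,dk\Big).\tag{A.1}$$

*Comparison of norms.* Let $\|\psi\|_{H^1}\lesssim\epsilon$ and $\kappa=e^k$. As in (5.2), we have $\|\nabla\mathbf e_k\|_{L^2}\lesssim\epsilon$ and $\|\nabla^n\mathbf e_k\|_{L^\infty}\lesssim\epsilon\kappa^n$ for $n\ge1$. Also $|\partial_k\mathbf e_k|\lesssim\epsilon$. Treating the cases $\kappa\ll\lambda$, $\kappa\approx\lambda$ and $\kappa\gg\lambda$ separately, we obtain
$$\|P_\lambda(\mathbf e_kf_k)-\mathbf e_{\log\lambda}P_\lambda f_k\|_{L^2}\lesssim\epsilon\min\big(\lambda/\kappa,(\kappa/\lambda)^5\big)\|f_k\|_{L^2}.$$

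For $q=4,\infty$, Gronwall's inequality bounds $\omega^k[f]$ and $\kappa^{-1}\nabla\omega^k[f]$ in $L^q$ by $\kappa^{1-2/q}\tilde f_k$, where
$$\tilde f_k=\int_0^ke^{(j-k)/3}\|f_j\|_{L^2}\,dj.$$
Hence $\|P_\lambda(F_k\omega^k[f]\psi_k)\|_{L^2}\lesssim\epsilon[\lambda:\kappa]^{1/2}\tilde f_k$. Since frames are isometries, integration in $k$ gives
$$\big|\|P_\lambda(\mathcal D\psi-o)\|_{L^2}-\|P_\lambda\psi\|_{L^2}\big|\lesssim\epsilon\sum_\kappa\min(1,\kappa/\lambda)^5\|P_\kappa\psi\|_{L^2},$$
$$\big|\|P_\lambda L_\psi f\|_{L^2}-\|P_\lambda f\|_{L^2}\big|\lesssim\epsilon\sum_\kappa[\lambda:\kappa]^\sigma\|P_\kappa f\|_{L^2}.$$
Iterating these inequalities proves the comparison of envelopes in Proposition 1.3. It also proves
$$\|\mathcal D\psi-o\|_{H^s}\approx\|\psi\|_{H^s}\quad(1\le s\le4),\qquad\|L_\psi f\|_{H^s}\approx\|f\|_{H^s}\quad(-\delta\le s\le0).\tag{A.2}$$

*Lifting paths.* Each operator $f\mapsto A^k[f]\psi_k$ is compact on $\mathcal B$, because it is smoothing and $\psi_k$ decays at infinity. The integral of these operators converges in norm. By (A.1) and (A.2), $L_\psi$ is an injective Fredholm operator of index zero into the tangent space. Thus $\mathcal D$ is a local diffeomorphism at $\psi$.

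Consider a smooth path $u(s)$ in $o+H^4$ with $\|u(s)-o\|_{H^1}\lesssim\epsilon$, whose initial point has a small lift. By (A.2) and continuity, the lift stays $O(\epsilon)$ in $H^1$. It is bounded in $H^4$ and satisfies $\|\partial_s\psi\|_{L^2}\lesssim\|\partial_su\|_{L^2}$. It therefore converges in $\mathcal B$ at the end of any interval of existence. So the whole path lifts.

Given $u_0$, lift the path
$$k\mapsto\Pi\big(o+(u_0-o)_{<k}\big),$$
starting from $\psi=0$. The projection is well defined by Poincaré's inequality for $k\ge1$, and by Bernstein's inequality for $k\le1$. The $L^2$ speed of the path is $O(e^{-k})$, so the lift has a limit $\psi(0)$ as $k\to\infty$. Then lift $t\mapsto u(t)$, which remains small in $H^1$ by the energy inequality.

*Continuity.* For fixed $K$, the above path on $[0,K]$ depends continuously, in $H^4$, on $u_0\in o+H^1$. So does its lift. The rest of the lift has $L^2$ length $O(e^{-K})$. Hence convergence of $u_n(0)$ in $H^1$ implies convergence of $\psi_n(0)$ in $L^2$, and so in $H^{1-\delta}$.

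In the first formula of (A.1), the part $k>K$ has norm $O(e^{-\delta K})$ from $L^2$ to $H^{-\delta}$. The part $k\le K$ depends in a Lipschitz way on $\psi\in L^2$. Therefore
$$\|L_\psi-L_{\psi'}\|_{L^2\to H^{-\delta}}\to0\quad\text{as }\|\psi-\psi'\|_{L^2}\to0,$$
uniformly on the small ball of $H^1$.

Since $\partial_tu=L_\psi\partial_t\psi$, this and (A.2) give convergence of $\partial_t\psi_n(0)$ in $H^{-\delta}$. The same facts, together with $\|\mathcal D\psi-\mathcal D\psi'\|_{L^2}\lesssim\|\psi-\psi'\|_{L^2}$, give the converse assertion. ∎
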